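# Zariski-dense surface subgroups in lattices of semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible lattice in a centre-free semisimple real Lie group without compact factors contains a Zariski-dense Anosov closed surface subgroup, with the necessary exception of the non-uniform lattices of $\mathrm{PSL}_2(\mathbb R)$. In split groups the subgroup can be taken to be Hitchin. For uniform lattices we prove more: every Zariski-dense representation of a surface group can be virtually perturbed into the lattice. The construction uses Poincaré recurrence in place of exponential mixing.

## 1. Introduction

A *surface group* is the fundamental group of a closed orientable surface of genus at least 2. Douba [Do] records the expectation that every lattice in $\mathrm{SO}(n,1)$, $n\ge3$, contains a Zariski-dense surface subgroup. This is a case of the surface subgroup problem for lattices in semisimple groups. The best previous results known to me are the following.

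* **Dimension three.** The expectation holds by Cooper–Long–Reid [CLR] and Kahn–Markovic [KM1]. See also Kahn–Wright [KW].
* **Uniform lattices of rank one.** Surface subgroups exist by Hamenstädt [Ha] and Kahn–Rao [KR].
* **Non-uniform lattices in $\mathrm{SO}(n,1)$.** Douba [Do] gave one example in each dimension. Edelman-Muñoz and Zshornack [EZ] treated all the arithmetic ones. These surface groups contain parabolics.
* **Uniform lattices of higher rank.** Kahn–Labourie–Mozes [KLM] found surface subgroups under a "flip assumption", which holds for complex groups and fails for $\mathrm{SL}_n(\mathbb R)$. Luo–Yu [LY] found non-Hitchin surface subgroups for $\mathrm{PSL}_n(\mathbb R)$, $n\geq4$.
* **Special arithmetic families.** Zariski-dense Hitchin subgroups are known in $\mathrm{SL}_n(\mathbb Z)$ for $n=4$ and for odd $n$ [LT], and in many other lattices [Au]. Zariski-dense surface subgroups are known in $\mathrm{SL}_n(\mathbb Z)$ for all $n\ge3$ [ADLM].

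Throughout, $G$ is a nontrivial connected semisimple real Lie group with trivial centre and no compact factors. *Borel Anosov* means Anosov with respect to a minimal parabolic subgroup. In rank one this means convex cocompact.

**Theorem A.** *Let $\Gamma<G$ be an irreducible lattice, other than a non-uniform lattice in $\mathrm{PSL}_2(\mathbb R)$. Then $\Gamma$ contains a Zariski-dense Borel Anosov surface subgroup. If $G$ is split, the subgroup can be taken to be Hitchin.*

The excluded lattices are virtually free, so they contain no surface group. The theorem extends to groups with finite centre, because a finite central extension of a surface group splits over a subgroup of finite index.

**Corollary.**

1. *Every lattice in $\mathrm{SO}(n,1)$, $n\geq3$, or in $\mathrm{SU}(n,1)$, $n\ge2$, arithmetic or not, contains a Zariski-dense convex cocompact surface subgroup.*
2. *Every lattice in $\mathrm{SL}_n(\mathbb R)$, $n\ge3$, including $\mathrm{SL}_n(\mathbb Z)$, contains a Zariski-dense Hitchin surface subgroup.*

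Part 1 confirms the expectation in [Do]. Part 2 answers both parts of [LY, Question 1.2].

Let $\Lambda$ be a surface group with finite generating set $\mathcal S$, let $\rho:\Lambda\to G$ be a homomorphism, and let $O$ be a neighbourhood of $1\in G$. A homomorphism $\rho':\Lambda'\to G$, defined on a finite-index subgroup, is a *virtual $O$-perturbation* of $\rho$ if there is a map $f:\Lambda\to G$ with
$$f(\lambda\gamma)=\rho'(\lambda)f(\gamma),\qquad f(\gamma)^{-1}f(\gamma s)\in\rho(s)O\qquad(\lambda\in\Lambda',\ \gamma\in\Lambda,\ s\in\mathcal S).\tag{1}$$
Up to conjugation, this notion is due to Bowen [Bo]. He proved that representations of free groups can be virtually perturbed into any uniform lattice, and raised the same question for surface groups.

**Theorem B.** *Let $\Gamma<G$ be a uniform lattice and let $\rho:\Lambda\to G$ have Zariski-dense image. For every $O$, some virtual $O$-perturbation of $\rho$ takes values in $\Gamma$.*

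For Fuchsian $\rho$ in $\mathrm{PSL}_2(\mathbb R)$, this is the Ehrenpreis conjecture, proved in [KM2].

**Method.** We glue a surface from labelled polygons. Haar measure solves the equations for matching sides, but the resulting surface has branch points. To remove them, we choose the representation itself at random, so that the image of a separating curve $c$ is spread over an open set. This lets us insert periodically labelled lifts of $c$ while keeping the matching equations *exactly* true. We then slide all branch points onto these curves, cut along them, and reglue in a finite cover.

Two ideas come from [Bo]: passing from an invariant measure to an integer solution of matching equations, and treating finite cusp excursions by convexity.

We write $X=\Gamma\backslash G$, with invariant probability measure $m$, and $\mathrm{vol}$ for Haar measure on $G$.

## 2. The closing theorem

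Let $S$ be a closed surface of genus $n$, with
$$\Lambda=\pi_1S=\langle a_1,b_1,\dots,a_n,b_n\mid [a_1,b_1]\cdots[a_n,b_n]\rangle .$$
Fix $p$ with $2<p<n$. Put $c=[a_1,b_1]\cdots[a_p,b_p]$ and $\mathcal S=\{a_1,b_1,\dots,a_n,b_n,c\}$. Give $S$ the cell structure with one vertex, oriented edges $\mathcal S$, and two faces with boundary words
$$[a_1,b_1]\cdots[a_p,b_p]\,c^{-1},\qquad c\,[a_{p+1},b_{p+1}]\cdots[a_n,b_n].$$

The universal cover $\tilde S$ has vertex set $\Lambda$ and edges $\gamma\to\gamma s$. Let $D_+$ and $D_-$ be the faces containing the edge $1\to c$. Their four sides adjacent to this edge are
$$1\to a_1,\qquad 1\to b_n,\qquad c\to cb_p,\qquad c\to ca_{p+1}.$$
Call these sides, and the letters $a_1,b_n,b_p,a_{p+1}$, *flanking*.

Let $F$ be the subgroup generated by a set $\mathcal T\subset\{a_i,b_i:1<i<p\}$. It contains neither $c$ nor a flanking letter. The *clusters* of a subset of $\Lambda$ are its connected components, where two vertices are adjacent if they lie on a common face.

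**Theorem 2.1.** *Let $\Gamma<G$ be a lattice and $\rho:\Lambda\to G$ a homomorphism. Assume the following.*

* **(H1)** *There is a continuous family of homomorphisms $\rho_g:\Lambda\to G$, indexed by an open neighbourhood $W$ of $\rho(c)$, such that $\rho_{\rho(c)}=\rho$ and $\rho_g(c)=g$, and such that $\rho_g=\rho$ on $\mathcal T$ and on the flanking letters.*
* **(H2)** *There are an epimorphism $\chi:F\to\mathbb Z$ and a compact set $\Omega_1\subset X$ meeting every $\rho(\ker\chi)$-orbit.*
* **(H3)** *There is a compact set $\Omega_2\subset X$ such that, for almost every $(x,g)\in X\times W$, all clusters of $\{\gamma:x\rho_g(\gamma)\notin\Omega_2\}$ are finite.*

*Then for every $O$, some virtual $O$-perturbation of $\rho$ takes values in $\Gamma$.*

If $X$ is compact and $\mathcal T\neq\emptyset$, then (H2) and (H3) hold trivially.

*Proof.* Shrink $W$ so that each set $\{\rho_g(s):g\in W\}$ is bounded, and so that some bounded symmetric open neighbourhood $U$ of $1$ satisfies $U\rho_g(s)U\subset\rho(s)O$ for all $g\in W$ and $s\in\mathcal S$. Let $\nu$ be normalized Haar measure on $W$.

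### Step 1. Closed chains and an exact coupling

For every $x\in X$ there are $g_1,\dots,g_k\in W$ with $xg_1\cdots g_k=x$. Indeed, put $h=\rho(c)$. Poincaré recurrence gives $u,u'$ arbitrarily close to $1$ and $k\geq2$ with $xuh^k=xu'$. Take the sequence $uh,h,\dots,h,hu'^{-1}$.

For such a closed chain, choose a symmetric open neighbourhood $V\subset U$ of $1$ such that $Vg_iV\subset W$ for all $i$, and such that $v\mapsto x'v$ is injective on $V$ for every point $x'$ of the chain. Finitely many of the sets $xV$ cover $\Omega_1$.

Index all positions in the corresponding chains by a finite ordered set $I$, with successor permutation $r\mapsto r^+$. We obtain $x_r\in X$, $g_r\in W$ and neighbourhoods $V_r$, with $x_rg_r=x_{r^+}$ and $V_r=V_{r^+}$. Put
$$B_r=x_rV_r,\qquad B=\bigcup_rB_r\supset\Omega_1,\qquad q_r=\frac{\mathrm{vol}\,V_r}{\mathrm{vol}\,W}\le 1,$$
$$E_r=\{(x_ru,\ u^{-1}g_ru'):u,u'\in V_r\}\subset X\times W.$$
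Since $G$ is unimodular, for all $x,x'\in X$ we have
$$\nu\{g:(x,g)\in E_r\}=q_r1_{B_r}(x),\qquad \nu\{g:(x'g^{-1},g)\in E_r\}=q_r1_{B_{r^+}}(x').\tag{2}$$

Fix an integer $N>\sum_r1/q_r$, so that $N>|I|$. Put $Y=X\times\mathbb Z/N$, and call the second coordinate the *phase*. For $x\in B_r$, set
$$j_r(x)=\#\{r'<r:x\in B_{r'}\},$$
and call $(x,j_r(x))$ a *root of type $r$*. A root has only one type. Every point of $B\times\{0\}$ is a root, and every fibre of $Y\to X$ contains a non-root.

For $(x,g)\in X\times W$, define a probability measure $\pi_{x,g}$ on $(\mathbb Z/N)^2$ as follows.

* For each $r$ with $(x,g)\in E_r$, put mass $1/(Nq_r)$ on $(j_r(x),j_{r^+}(xg))$.
* Spread the remaining mass uniformly over the pairs $(j,j')$ for which neither $(x,j)$ nor $(xg,j')$ is a root.

**Claim.** *If $(x,g)$ has law $m\times\nu$ and $(j,j')$ has conditional law $\pi_{x,g}$, then $(x,j)$ and $(xg,j')$ each have law $m\times\mathrm{uniform}$.*

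Condition on $x$. By (2), each root over $x$ has probability $1/N$. The non-roots are equally likely, so each of them also has probability $1/N$. Since $(xg,g)$ also has law $m\times\nu$, the second formula in (2) treats $(xg,j')$ in the same way. This proves the claim.

### Step 2. Labels

Choose Borel maps $y\mapsto\tilde y$ and $y\mapsto\varphi(y)$ from $Y$ to $G$ with these properties: $\tilde y$ lifts the $X$-coordinate of $y$; we have $\tilde y\in\varphi(y)U$; and $\varphi$ takes finitely many values on each compact set. They come from a locally finite partition of $X$ into small Borel sets. On roots we make a specific choice. Fix lifts $\tilde x_r\in G$. For the root $y$ of type $r$ over $x_ru$, with $u\in V_r$, put $\varphi(y)=\tilde x_r$ and $\tilde y=\tilde x_ru$.

If $y$ lies over $x$ and $y'$ lies over $xh$, put
$$\beta(y,h,y')=\tilde y\,h\,\tilde y'^{-1}\in\Gamma .$$

Let $F$ act on $Y$ by $(x,j)w=(x\rho(w),\,j+\chi(w))$. The *level* of $y$ is the least $\mathcal T$-length of an element $w\in F$ for which $yw$ is a root. By (H2), every $F$-orbit meets the open set $B\times\{0\}$. Hence the level is bounded on compact sets.

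Choose $L$ bounding the level of all points of $Y$ that lie over either of the following sets:

* $\Omega_2$;
* the set of points $x\rho_g(\gamma)$, where $g\in W$, $\gamma$ is a vertex of $D_+$ or $D_-$, and $x\in B$ or $xg\in B$.

Call $y$ *good* if its level is at most $L$, and *bad* otherwise. The good points form a relatively compact set.

Define the *type* $\tau(y)$ of a good point by induction on its level. Roots already have types. At positive level, let $s$ be the first letter of $\mathcal T^{\pm1}$, in some fixed order, for which $ys$ has smaller level. Put
$$\tau(y)=\big(\varphi(y),\ s,\ \beta(y,\rho(s),ys),\ \tau(ys)\big).$$
There are finitely many types. The type of $y$ determines $\varphi(y)$ and the level of $y$.

Suppose that $(x,g)$ is given and that each vertex $\gamma$ of a face carries a point $y_\gamma\in Y$ over $x\rho_g(\gamma)$. Label that vertex by $\varphi(y_\gamma)$ and, if $y_\gamma$ is good, by $\tau(y_\gamma)$. The label of a side $\gamma\to\gamma s$ consists of the letter $s$, the labels of its ends, and the element $\beta=\beta(y_\gamma,\rho_g(s),y_{\gamma s})$. A side is *good* if both its ends are good. Good sides have only a finite set $\mathcal E$ of possible labels.

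All faces used in the gluing will have three properties.

* **(a)** The product of the elements $\beta^{\pm1}$ around the face is $1$. Each side $v\to v'$ with letter $s$ satisfies $\varphi(v)^{-1}\beta\,\varphi(v')\in\rho(s)O$.
* **(b)** Suppose a side leaves a good vertex of level $k\geq1$ in the direction $s$ recorded in its type. Then it ends at level $k-1$, and its label is determined by that type.
* **(c)** If one end of the $c$-side is a root, then both are. The side then goes from some type $r$ to type $r^+$, and $\beta=\tilde x_rg_r\tilde x_{r^+}^{-1}$.

Property (a) is automatic, because $\rho_g$ is a homomorphism and $U\rho_g(s)U\subset\rho(s)O$.

### Step 3. Solving the matching equations

Choose $(x,g)$ with law $m\times\nu$. Independently, choose a function $j:\Lambda\to\mathbb Z/N$ satisfying $j(\gamma w)=j(\gamma)+\chi(w)$ for $w\in F$, uniformly and independently on the cosets $\gamma F$. Put
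$$y_\gamma=(x\rho_g(\gamma),\,j(\gamma)).$$
This gives a random labelling of $\tilde S$ whose law is $\Lambda$-invariant. It satisfies (b), since $y_{\gamma w}=y_\gamma w$ for $w\in F$.

For a labelled face $D$, let $\partial D\in\mathbb Z^{\mathcal E}$ count its good sides, with the signs given by its boundary word. Every letter occurs once with each sign in the two boundary words. Invariance therefore gives
$$\mathbb E[\partial D_++\partial D_-]=0.\tag{3}$$

Group the faces into *pieces*. A face without bad vertices is a piece by itself. For each cluster of bad vertices, the faces meeting it form one piece, glued along the edges that have a bad end. By (H3), all pieces are almost surely finite. The free sides of a piece are exactly its good sides. Its bad vertices are interior and unbranched.

For a piece $\Pi$, let $|\Pi|$ be its number of faces and put $\partial\Pi=\sum_{D\subset\Pi}\partial D$. Let $\Pi_\pm$ be the piece containing $D_\pm$. Let every face $D$ distribute the vector $\partial D$ equally among the faces of its piece. By invariance, the expected amounts sent and received by $D_+$ and $D_-$ together are equal (the mass transport principle). Thus
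$$\mathbb E\left[\frac{\partial\Pi_+}{|\Pi_+|}+\frac{\partial\Pi_-}{|\Pi_-|}\right]=\mathbb E[\partial D_++\partial D_-].\tag{4}$$

We now alter the two random pieces $\Pi_\pm$ to obtain (c). Consider the event
$$\mathcal A=\{x\in B\text{ or }xg\in B\}.$$
On $\mathcal A$, all vertices of $D_\pm$ are good whatever their phases, so $\Pi_\pm=D_\pm$. On this event, replace the phases at the two vertices $1$ and $c$ by a fresh sample from $\pi_{x,g}$. Leave all other phases unchanged, and recompute the labels of the two faces.

Property (c) now holds on $\mathcal A$ by the definition of $\pi_{x,g}$. Off $\mathcal A$ it holds because neither end of the $c$-side is a root. Other faces of $\Pi_\pm$ have a bad vertex, so by the choice of $L$ their $c$-sides have no root as an end. Property (b) is preserved, since no side of $D_\pm$ with letter in $\mathcal T$ touches $1$ or $c$.

Equation (4) remains true, because its two sides change by the same amount. Equation (3) also remains true, as we check side by side.

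* The $c$-sides of $D_+$ and $D_-$ have the same label and opposite signs, so they cancel.
* Sides not touching $1$ or $c$ are unchanged.
* The label of each flanking side has the same law as before. Indeed, off $\mathcal A$ the measure $\pi_{x,g}$ is uniform, which is already the conditional law of $(j(1),j(c))$, as $c\notin F$. So after the alteration this pair has conditional law $\pi_{x,g}$ for every $(x,g)$. By the Claim, $y_1$ and $y_c$ keep their laws. Now consider $1\to a_1$. Since $\rho_g(a_1)$ **does not depend on $g$**, the label of this side is a function of $y_1$ and $j(a_1)$ alone. Since $a_1\notin F$, the phase $j(a_1)$ is uniform and independent of $y_1$, both before and after the alteration. The other three flanking sides are treated identically.

Thus the left side of (4) vanishes for the altered pieces. Its integrand is bounded, so we obtain an absolutely convergent relation $\sum_iw_i\,\partial\Pi_i=0$. Here the $w_i$ are positive, and the $\Pi_i$ form a nonempty countable family of pieces whose faces satisfy (a), (b) and (c).

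It follows that $0$ lies in the convex hull of the vectors $\partial\Pi_i$. Otherwise, some nonzero linear functional on their finite-dimensional span would be nonnegative on all of them. The relation would force it to vanish on all of them, which is absurd. Since the vectors are integral, some nonempty finite list of these pieces, with repetitions, has total boundary zero.

Glue the free sides of these pieces in pairs with equal labels and opposite signs. We get a closed labelled surface, possibly disconnected. It is a branched cover of $S$, branched only at good vertices.

### Step 4. Moving the branch points to the roots

Suppose that no vertex of level greater than $k$ is branched, where $1\le k\le L$. Let $v$ be a vertex of level $k$ and local degree $d$. Let $s$ be the direction recorded in its type.

Exactly $d$ edges leave $v$ in direction $s$. By (b), they have identical labels and end at level $k-1$. Cut along them. A neighbourhood of $v$ falls into $d$ sectors, each making one full turn. Glue the two sides bounding each sector to each other.

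This regluing respects labels and replaces $v$ by $d$ unbranched vertices. The only other vertices affected have level $k-1$. Doing this for $k=L,L-1,\dots,1$, we reach a surface branched only at roots.

### Step 5. Removing the branch points

Cut along all $c$-edges joining roots. By (c), this cuts every $c$-edge at every root. A neighbourhood of a root therefore falls into half-discs, each mapping injectively to $S$. We obtain a compact surface $\Sigma$ immersed in $S$, without branch points, whose boundary lies over $c$.

By (c), each boundary circle of $\Sigma$ reads some cycle of the permutation $r\mapsto r^+$, repeated some number $d$ of times. For each cycle, the sum of these numbers $d$ is the same on the two sides of $c$.

Every component of $\Sigma$ has negative Euler characteristic, as one sees by pulling back a hyperbolic metric in which $c$ is geodesic. Let $d_0$ be a large common multiple of the numbers $d$. Cap each boundary circle by a disc with a cone point of order $d_0/d$. The resulting closed orbifolds are hyperbolic, so they have finite manifold covers. Remove the preimages of the caps, and take disjoint copies to equalize the degrees. We obtain a cover of $\Sigma$ of constant degree in which every boundary circle reads its cycle exactly $d_0$ times.

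For each cycle there are now equally many boundary circles on the two sides of $c$. Glue them in pairs, respecting labels. The result is a finite unbranched cover of $S$ whose faces satisfy (a).

Choose a vertex $v$ of this cover, and let $\Lambda'<\Lambda$ be the fundamental group of its component, based at $v$. For $\gamma\in\Lambda$, let $\beta_\gamma\in\Gamma$ be the product of the elements $\beta^{\pm1}$ along the lift, starting at $v$, of a word for $\gamma$. By (a), this does not depend on the word. Then $\rho'(\lambda)=\beta_\lambda$ and $f(\gamma)=\beta_\gamma\,\varphi(v\gamma)$ satisfy (1). ∎

We will verify (H1) with the following lemma. A *block* is a set of consecutive handles $(a_i,b_i)$.

**Lemma 2.2.** *Suppose that on each side of $c$ there is a block containing no flanking letter and no letter of $\mathcal T$, whose image under $\mathrm{Ad}\circ\rho$ fixes no nonzero vector of $\mathfrak g$. Then (H1) holds.*

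*Proof.* The product-of-commutators map $G^{2k}\to G$ is a submersion at every tuple fixing no nonzero vector of $\mathfrak g$ [Go, §3.7]. Vary only the two blocks, using local sections of these submersions. This makes the product of commutators equal to $g$ on one side and to $g^{-1}$ on the other. ∎

## 3. Properties inherited by perturbations

Fix a Cartan decomposition $G=KA^+K$, with Cartan projection $\kappa:G\to\mathfrak a^+$ and simple restricted roots $\Delta$. Let $P$ be the associated minimal parabolic subgroup, and $o\in G/K$ the base point.

A representation $\rho$ is Borel Anosov if and only if $\alpha(\kappa(\rho\gamma))\geq C^{-1}|\gamma|-C$ for some $C>0$ and all $\alpha\in\Delta$, $\gamma\in\Lambda$. Equivalently, its orbit map sends geodesics to uniform Morse quasigeodesics. Moreover, a path that is Morse on a sufficiently large scale is globally Morse, with uniform constants [KLP]. Anosov representations of $\Lambda$ are discrete and faithful.

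Let $\rho$ be Borel Anosov and let $O$ be small. A map $f$ satisfying the second condition in (1) is close to a translate of $\rho$ on every ball of a large fixed radius. So it too sends geodesics to uniform Morse quasigeodesics. This gives two standard consequences.

* **(A1)** Virtual $O$-perturbations of $\rho$ are Borel Anosov. As $O$ shrinks, their limit maps, translated by $f(1)^{-1}$, converge pointwise to that of $\rho$.
* **(A2)** There are a neighbourhood $\mathcal N$ of $\rho$, a compact set $D\subset G$ and a number $R_0$ with the following property. For every $\sigma\in\mathcal N$ and every geodesic segment $(\gamma_i)$ in $\Lambda$, there are $h\in G$ and $t_i\in A$ such that $\sigma(\gamma_i)\in ht_iD$, and $t_i^{-1}t_j\in A^+$ whenever $j-i\geq R_0$.

In (A2), the Morse property puts the segment near a flat. Uniform regularity then forces all the long increments into the same Weyl chamber.

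**Lemma 3.1.** *If $\rho$ has Zariski-dense image, then so do its virtual $O$-perturbations, for $O$ small.*

*Proof.* We adapt Furstenberg's proof of the Borel density theorem. Let $\mathcal Z$ be the space of subalgebras of $\mathfrak g$ that are not ideals. It is compact, because ideals are isolated among subalgebras. Indeed, a subalgebra close to an ideal is the graph of a small homomorphism from that ideal to the complementary ideal. Such a homomorphism vanishes, since after complexification coroots must act with integer eigenvalues.

A subgroup that is not Zariski dense normalizes some $\mathfrak h\in\mathcal Z$. We may take the Lie algebra of its Zariski closure, unless that is a proper ideal. In that case the subgroup has finite projection to some simple factor, and we take the Lie algebra of a maximal compact subgroup of that factor containing the projection.

Suppose that for arbitrarily small $O$ there are such $\rho'$ and $\mathfrak h$. The map $\gamma\mapsto\mathrm{Ad}(f(\gamma))^{-1}\mathfrak h$ descends to the finite set $\Lambda'\backslash\Lambda$. Push the uniform probability measure forward to $\mathcal Z$. By (1), any weak limit of these measures as $O$ shrinks is $\rho(\Lambda)$-invariant.

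The pointwise stabilizer of the support of the limit measure is algebraic and normalized by $\rho(\Lambda)$. It is therefore normal in $G$. The Zariski-dense group $\rho(\Lambda)$ contains an element whose hyperbolic Jordan part is regular [BL]. In a Grassmannian, every recurrent point of an element is fixed by its hyperbolic part. By Poincaré recurrence, the stabilizer thus contains an element that is nontrivial in every simple factor. So the stabilizer is $G$, and the support consists of ideals. This is a contradiction. ∎

**Lemma 3.2.** *If $G$ is split and $\rho$ is Hitchin, then so are its virtual $O$-perturbations, for $O$ small.*

*Proof.* A representation is Hitchin exactly when it has a continuous equivariant positive map from the circle to $G/P$, and positivity can be tested on quadruples [FG]. Positive quadruples form a union of connected components of the space of pairwise transverse quadruples [Lu].

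By (A1), the limit map of $\rho'$ is continuous and transverse. For $O$ small, it sends one fixed cyclically ordered quadruple to a positive quadruple. The space of cyclically ordered quadruples is connected, so the limit map is positive. ∎

## 4. Proof of Theorem B

We may replace $\Lambda$ by a finite-index subgroup $\Lambda_0$. Indeed, a map $f$ on $\Lambda_0$ extends by $f(\gamma t)=f(\gamma)\rho(t)$, where $t$ runs over coset representatives. The extension satisfies (1) if the neighbourhood used for $\Lambda_0$ is small enough.

Let $\hat S\to S$ be an infinite cyclic cover. Its fundamental group contains $[\Lambda,\Lambda]$, so it fixes no nonzero vector of $\mathfrak g$. Among compact connected subsurfaces $\Sigma\subset\hat S$ with one boundary circle, choose one minimizing the dimension of the fixed space $\mathfrak g^{\pi_1\Sigma}$.

The complement of $\Sigma$ is connected and has positive genus. Its fundamental group is therefore generated by nonseparating simple loops based at a point of $\partial\Sigma$. Each such loop lies in a one-holed torus that can be attached to $\Sigma$ along an arc, giving a larger subsurface with one boundary circle. By minimality, each such loop fixes $\mathfrak g^{\pi_1\Sigma}$ pointwise. Hence so does $\pi_1\hat S$, and $\mathfrak g^{\pi_1\Sigma}=0$.

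A finite cyclic cover of large degree contains two disjoint copies of $\Sigma$, with complement of genus at least 5. Choose standard generators for this cover in which the two copies are blocks on opposite sides of $c$. Use four other handles for the flanking letters, and a fifth for a one-letter set $\mathcal T$. Lemma 2.2 gives (H1). Since $X$ is compact, Theorem 2.1 applies. ∎

## 5. Cusps

Say that a representation $\sigma$ has *returning rays* for a compact set $\Omega\subset X$ if the following holds for almost every $x\in X$: every geodesic ray $(\gamma_k)$ in $\Lambda$ satisfies $x\sigma(\gamma_k)\in\Omega$ for infinitely many $k$.

### 5.1. From rays to clusters

**Lemma 5.1.** *Assume (H1) and (H2), with the family $(\rho_g)$ bounded. If all $\rho_g$ have returning rays for the same compact set $\Omega$, then (H3) holds.*

*Proof.* Let $\Omega'$ be any compact neighbourhood of $\Omega_1$. By (H2) and compactness, there are finitely many $w\in F$ with $\chi(w)=1$ such that each point of $\Omega'$ is moved into $\Omega'$ by one of the $\rho(w)$. Iterating gives the following statement.

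$(*)$ *For each $x\in\Omega'$ there is a proper infinite edge path from $1$ in the Cayley graph of $F$ along which $x\rho(\cdot)$ stays in a compact set depending only on $\Omega'$.*

Compactify $\tilde S$ to a closed disc. The group $F$ is finitely generated and of infinite index, so its limit set $\partial F$ is a proper closed subset of the circle. Hence every open arc contains a translate of $\partial F$.

The endpoint pairs $(z^-,z^+)$ of bi-infinite geodesics through $1$ form a compact set of pairs of distinct points. So there is a finite set $T\subset\Lambda$ such that, for every such pair, each of the two complementary arcs contains $t\,\partial F$ for some $t\in T$. Let $Z_t$ be the union of a fixed path from $1$ to $t$ and the translate by $t$ of the Cayley graph of $F$.

Recall that $\rho_g|_F=\rho|_F$. By $(*)$, there is a compact set $\Omega''$ with this property: whenever $x\rho_g(\gamma)\in\Omega$ and $t\in T$, the graph $\gamma Z_t$ contains a proper infinite path from $\gamma$ along which $x\rho_g(\cdot)$ stays in $\Omega''$. Choose $\Omega_2$ so large that any face with a vertex mapped into $\Omega''$ has all its vertices mapped into $\Omega_2$.

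Fix $(x,g)$ for which all rays return, and suppose there is an infinite cluster. The faces meeting it form an unbounded connected subcomplex $\mathcal C$, none of whose vertices maps into $\Omega''$. Take a geodesic ray $(\gamma_k)$ from a vertex $v\in\mathcal C$ to a point $z$ of the circle at which $\mathcal C$ accumulates. Along a subsequence we have $x\rho_g(\gamma_k)\in\Omega$, and $(\gamma_k^{-1}v,\gamma_k^{-1}z)$ converges to a pair $(z^-,z^+)$ as above. Choose $t,t'\in T$ for its two complementary arcs.

The closure of $Z_t\cup Z_{t'}$ misses small half-disc neighbourhoods of $z^-$ and $z^+$. For each $k$ in the subsequence, $Z_t\cup Z_{t'}$ contains a proper bi-infinite path disjoint from $\gamma_k^{-1}\mathcal C$, with one end accumulating in each arc. The closure of this path separates the two neighbourhoods. But for large $k$ the path-connected set $\gamma_k^{-1}\mathcal C$ meets both of them. This is a contradiction. ∎

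### 5.2. Groups with a factor of higher rank

**Proposition 5.2.** *Let $\Gamma$ be irreducible. Suppose $G$ has a simple factor $G_1$ of real rank at least 2, with highest restricted root $\theta$. Let $\rho_1$ be Borel Anosov, and suppose that*
$$\sum_{\gamma\in\Lambda}e^{-s\,\theta(\kappa(\rho_1\gamma))}<\infty\quad\text{for some }s\in(0,\tfrac12).\tag{5}$$
*Then all representations in some neighbourhood of $\rho_1$ have returning rays for one compact set $\Omega$.*

*Proof.* Write $(g\cdot\psi)(x)=\psi(xg)$. By irreducibility, $L^2_0(X)$ has no nonzero $G_1$-invariant vector. Oh's bound [Oh, Theorem 1.1], applied to the strongly orthogonal system $\{\theta\}$, gives
$$|\langle t\cdot\psi,\psi'\rangle|\le Ce^{-s\theta(\log t)}\|\psi\|_2\|\psi'\|_2\tag{6}$$
for $t\in A^+$ and $K$-invariant $\psi,\psi'\in L^2_0(X)$.

*A one-step estimate.* Let $N^-$ be the unipotent radical of the parabolic opposite to $P$. Fix compact neighbourhoods $P_1$, $N_1$, $Q$ of the identity in $P$, $N^-$, $G$ respectively. There are compact sets $P_2\subset P$ and $N_2\subset N^-$ with
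$$t^{-1}P_1t\subset P_2,\qquad tN_1t^{-1}\subset N_2\qquad(t\in A^+).$$
Put $P_3=P_2P_1$. Let $Q'$ be a compact bi-$K$-invariant set containing $N_1P_1$ and $QN_2^{-1}$.

Write $T_Q\psi(x)=\int_Q\psi(xq)\,dq$. For a closed set $E\subset X$, put
$$M(E)=\|T_Q1_{EP_1}\|_2 .$$
Then $m(E)\le CM(E)$. We claim that for closed sets $J,E\subset X$ and $t\in A^+$,
$$M(J\cap Et^{-1})\le C\big(m(J')^{1/2}+e^{-s\theta(\log t)}\big)M(E),\qquad\text{where }J'=JP_1Q^{-1}.\tag{7}$$

Since $(J\cap Et^{-1})P_1\subset JP_1\cap EP_2t^{-1}$, we have
$$T_Q1_{(J\cap Et^{-1})P_1}(x)\le1_{J'}(x)\int_Q1_{EP_2}(xqt)\,dq .$$
Let $u\in N_1$ and $v\in P_1$. If $q\in Q$ and $xqt\in EP_2$, then $\bar q=q\,tu^{-1}t^{-1}$ lies in $Q'$, and $x\bar q\,t\,uv=xqtv\in EP_3$. So the last integral is at most $\int_{Q'}1_{EP_3}(x\bar q\,t\,uv)\,d\bar q$. Averaging over $uv$ in the neighbourhood $N_1P_1$ of $1\in G$ gives
$$T_Q1_{(J\cap Et^{-1})P_1}\le C\,1_{J'}\,T_{Q'}(t\cdot\psi),\qquad\text{where }\psi=T_{Q'}1_{EP_3}.$$

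The function $\psi$ is $K$-invariant, and $T_{Q'}$ factors through the projection onto $K$-invariant functions. Split $\psi$ into its mean and its mean-zero part, and apply (6). This gives (7) with $\|\psi\|_2$ in place of $M(E)$.

Finally, cover $P_3$ by finitely many sets $P_1v_i$, and cover each $Q'v_i^{-1}$ by finitely many left translates of $Q$. This bounds $\psi$ by a fixed finite sum of translates of $T_Q1_{EP_1}$. Thus $\|\psi\|_2\le CM(E)$, which proves (7).

*Counting geodesics.* Take $\mathcal N$, $D$, $R_0$ from (A2) for $\rho_1$. Given $\Omega$, let $J$ be the closure of $(X\smallsetminus\Omega)D^{-1}$. The number $\eta=m(J')^{1/2}$ tends to $0$ as $\Omega$ exhausts $X$.

Let $\sigma\in\mathcal N$ and let $R\geq R_0$ be an integer. Let $(\gamma_i)$ be a geodesic segment from $1$ of length $kR$, and put $\delta_i=\gamma_{iR}^{-1}\gamma_{(i+1)R}$. If $x\sigma(\gamma_{iR})\notin\Omega$, then $xht_{iR}\in J$. Moreover, $\log(t_{iR}^{-1}t_{(i+1)R})$ is within a bounded distance of $\kappa(\sigma\delta_i)$. Iterating (7) gives
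$$m\{x:x\sigma(\gamma_{iR})\notin\Omega\text{ for }0\le i<k\}\le C\prod_{i<k}C\big(\eta+e^{-s\theta(\kappa(\sigma\delta_i))}\big),$$
with $C$ independent of $\sigma$, $R$, $\Omega$ and the segment.

Sum over all possible $(\delta_0,\dots,\delta_{k-1})$. The set of $x$ for which some ray from $1$ never meets $\Omega$ has measure at most
$$C\Big(C\sum_{|\delta|=R}\big(\eta+e^{-s\theta(\kappa(\sigma\delta))}\big)\Big)^k\quad\text{for every }k.$$
By (5), we can choose $R$ with $C\sum_{|\delta|=R}e^{-s\theta(\kappa(\rho_1\delta))}<\frac14$. Shrink $\mathcal N$ so that this holds for all $\sigma\in\mathcal N$. Then choose $\Omega$ with $C\eta\,\#\{\delta:|\delta|=R\}<\frac14$.

The set in question is then null. Its countably many $\sigma(\Lambda)$-translates contain every $x$ for which some ray returns only finitely often. ∎

### 5.3. The model representation

Choose an $\mathfrak{sl}_2$-triple $(e_+,h_0,e_-)$, compatible with the Cartan involution, in which $h_0\in\mathfrak a$ satisfies $\alpha(h_0)=2$ for all $\alpha\in\Delta$. It is obtained by adding suitably scaled root vectors, one for each simple root. The eigenvalues of $\mathrm{ad}\,h_0$ are even, so the span $\mathfrak s$ of the triple integrates to a homomorphism $\iota:\mathrm{PSL}_2(\mathbb R)\to G$.

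Realize $\Lambda$ as a cocompact Fuchsian group, and put $\rho_0=\iota|_\Lambda$. Let $d(\gamma)$ be the displacement of the base point of $\mathbb H^2$ under $\gamma$. Then
$$\alpha(\kappa(\rho_0\gamma))=d(\gamma)\quad(\alpha\in\Delta),\qquad\sum_\gamma e^{-u\,d(\gamma)}<\infty\quad(u>1).\tag{8}$$
So $\rho_0$ is Borel Anosov. It is Hitchin when $G$ is split.

To *bend* a handle is to conjugate the images of $a_i$ and $b_i$ by an element centralizing the image of $[a_i,b_i]$. This is the classical deformation of Thurston and Johnson–Millson.

**Lemma 5.3.** *A block of $\dim G$ handles of $\rho_0$ can be given Zariski-dense image by arbitrarily small bendings of its handles.*

*Proof.* The Zariski closure of each unbent handle has Lie algebra $\mathfrak s$. By induction on dimension, it suffices to show the following. If $\mathfrak h\supset\mathfrak s$ is a proper subalgebra and $w\in\mathrm{PSL}_2(\mathbb R)$ is hyperbolic, then there are elements $z$ arbitrarily close to $1$ that centralize $\iota(w)$ and satisfy $\mathrm{Ad}(z)\mathfrak s\not\subset\mathfrak h$.

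We may assume that $w$ is diagonal. Let $\mathfrak g_k$ be the $k$-eigenspace of $\mathrm{ad}\,h_0$. If the assertion fails, then $\mathfrak h$ contains $[\mathfrak g_0,e_\pm]=\mathfrak g_{\pm2}$. Applying $\mathrm{ad}\,e_\pm$ repeatedly, it contains every $\mathfrak g_k$ with $k\neq0$. These spaces generate an ideal meeting every simple factor, so $\mathfrak h=\mathfrak g$. ∎

**Proposition 5.4.** *Let $\Gamma$ be an irreducible non-uniform lattice, with $G\not\cong\mathrm{PSL}_2(\mathbb R)$. There is a representation $\rho_1$, equal to $\rho_0$ or obtained from it by an arbitrarily small bending of the first handle, with the following property. All Zariski-dense representations in some neighbourhood of $\rho_1$ have returning rays for one compact set $\Omega$.*

*Proof.* **Case 1: some simple factor $G_1$ has rank at least 2.** By Proposition 5.2, it suffices to verify (5). Unless the restricted root system of $G_1$ is $A_2$, its highest root has height at least 3. Then (8) gives (5) for $\rho_1=\rho_0$ and $s=2/5$.

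In type $A_2$, the chosen root vectors generate a subalgebra $\mathfrak{sl}_3(\mathbb R)$ of the Lie algebra of $G_1$, with the same restricted roots. Bend the first handle slightly in the corresponding subgroup, as in Lemma 5.3. We can arrange that the $G_1$-component of $\rho_1$ is a non-Fuchsian Hitchin representation in $\mathrm{SL}_3(\mathbb R)$.

This representation divides a strictly convex domain that is not an ellipse. By Crampon [Cr], its critical exponent for the Hilbert metric $d_H$ is strictly less than $1$. For a base point $y$ of the domain and a matrix $g$ preserving the domain,
$$2d_H(y,gy)\le\log\big(\|g\|\,\|g^{-1}\|\big)+C=\theta(\kappa(g))+C .$$
Hence (5) holds for $s$ slightly less than $\frac12$.

**Case 2: all simple factors have rank one.** Take $\rho_1=\rho_0$. Normalize the metric $d_i$ on the $i$-th factor of $G/K$ to have maximal sectional curvature $-1$. Let $h_i$ be its volume entropy, a positive integer. For $\xi=(\xi_i)\in G/P$, put $b_\xi=\sum_ih_ib_{\xi_i}$, where $b_{\xi_i}$ is the Busemann function vanishing at $o$.

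There is a countable $\Gamma$-invariant family of disjoint horoballs $\{b_\xi<t_\xi\}$ whose complement is $\Gamma$-cocompact. For one factor this is [GR]. For several factors, $\Gamma$ is arithmetic by Margulis's theorem and has $\mathbb Q$-rank one, and this is reduction theory; see [Pr].

Let $\Omega\subset X$ correspond to a large closed neighbourhood of that complement. For $\sigma$ near $\rho_0$, the orbit of a ray that stays outside $\Omega$ lifts to a sequence inside a single horoball. There are only countably many horoballs, so it suffices to prove that
$$b_\xi(\sigma(\gamma)o)\to+\infty\ \text{ as }\gamma\to\infty,\quad\text{for almost every }\xi\in G/P.\tag{9}$$

Harish-Chandra's estimate for his spherical function reads
$$\Xi(g)=\int_{G/P}e^{-b_\xi(go)/2}\,d\xi\le C\prod_i\big(1+d_i(o,go)\big)\,e^{-h_id_i(o,go)/2}.$$
So (9) holds whenever $\sum_\gamma\Xi(\sigma\gamma)<\infty$. Since $G\not\cong\mathrm{PSL}_2(\mathbb R)$, we have $\sum h_i\geq2$, and there are three possibilities.

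* *$\sum h_i\geq3$.* For $\sigma$ near $\rho_0$, stability of quasigeodesics gives $d_i(o,\sigma(\gamma)o)\geq\frac34d(\gamma)-C$. The series converges by (8), as $\frac32\cdot\frac34>1$.
* *$G=\mathrm{PSL}_2(\mathbb R)^2$.* The two components of $\sigma$ are Fuchsian, and they are not conjugate because $\sigma$ is Zariski dense. By Bishop–Steger [BS], the critical exponent of $(d_1+d_2)/2$ is strictly less than $1$. The series again converges.
* *$G=\mathrm{PSL}_2(\mathbb C)$.* Here $\sigma$ is quasi-Fuchsian, so its limit set has measure zero. The convergence in (9) holds for every $\xi$ outside the limit set. ∎

## 6. Proof of Theorem A

Take $p$ and $n-p$ large. Reserve three disjoint blocks of $\dim G$ handles, none containing a flanking letter: blocks $I_0$ and $I_1$ among the first $p$ handles, and a block $I_2$ among the others. Reserve one more handle $(a_l,b_l)$ with $1<l<p$.

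Let $\mathcal T$ consist of $a_l$ and the letters of $I_0$. Define $\chi(a_l)=1$, and let $\chi$ vanish on the letters of $I_0$.

If $\Gamma$ is non-uniform, take $\rho_1$ and its neighbourhood $\mathcal N$ from Proposition 5.4. Otherwise take $\rho_1=\rho_0$ and any neighbourhood $\mathcal N$. We may assume that $\mathcal N$ is open and consists of Borel Anosov representations, which are Hitchin if $G$ is split. By Lemma 5.3, further small bendings give $\rho\in\mathcal N$ for which each of the three blocks has Zariski-dense image.

We check the hypotheses of Theorem 2.1. Lemma 2.2, applied to $I_1$ and $I_2$, gives (H1). Shrink $W$ so that the family $(\rho_g)$ is bounded and lies in $\mathcal N$. Every $\rho_g$ is Zariski dense, since it agrees with $\rho$ on $I_0$.

If $\Gamma$ is uniform, (H2) and (H3) are trivial. Otherwise we use the uniform recurrence theorem of Eskin–Margulis [EM]. For a finitely supported symmetric probability measure generating a Zariski-dense subgroup of $G$, it gives one compact subset of $X$ that the random walk reaches with positive probability from every starting point. Applied to the image of $I_0\subset\ker\chi$, this gives (H2). Proposition 5.4 and Lemma 5.1 then give (H3).

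Theorem 2.1 now provides virtual $O$-perturbations $\rho':\Lambda'\to\Gamma$ for arbitrarily small $O$. For $O$ small, $\rho'$ is Borel Anosov by (A1), and hence faithful. It is Zariski dense by Lemma 3.1, and Hitchin in the split case by Lemma 3.2. Since $\Lambda'$ is a surface group, $\rho'(\Lambda')$ is the required subgroup. ∎
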